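# The inverse boundary crossing problem in $\mathbb R^d$: a Minkowski problem for caloric measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prescribe the joint law of the time at which Brownian motion in $\mathbb R^d$ leaves a moving convex set and of the outer normal at the exit point. Every law with a continuous positive survival function is shown to arise from exactly one such set. The set depends concavely, in the sense of Minkowski addition, on the logarithm of the prescribed density. This gives an explicit Lipschitz stability estimate, which appears to be new even for Shiryaev's one-dimensional problem. Finally, the set is smooth with positive Gauss curvature on a time interval if and only if the law has a smooth positive density on that interval. Nothing further is assumed about earlier times.

*AMS subject classifications.* 60J65, 35R35, 52A20, 35J96.

*Key words.* Inverse boundary crossing problem, caloric measure, Minkowski problem, free boundary regularity.

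## 1. Introduction

Let $\{B_t\}_{t\ge0}$ be Brownian motion in $\mathbb R^d$, $d\ge1$, started at the origin. Let $\Sigma$ be the unit sphere, with surface measure $d\theta$ (counting measure if $d=1$). A *convex tube* is an open set $Q\subset(0,\infty)\times\mathbb R^d$ whose slices $Q_t=\{x\mid(t,x)\in Q\}$ are convex. Its exit time and support function are
$$\tau_Q=\inf\{t>0\mid B_t\notin Q_t\},\qquad h_Q(t,\theta)=\sup_{x\in Q_t}\theta\cdot x .$$
Write $\Theta$ for the outer unit normal of the slice at the exit point. That $\Theta$ is well defined is part of Theorem 1. Two problems arise.

1. *The boundary crossing problem:* given $Q$, find the law $\mathcal P[Q]$ of $(\tau_Q,\Theta)$ on the event $\{\tau_Q<\infty\}$.
2. *The inverse boundary crossing problem:* given a measure $\mu$ on $(0,\infty)\times\Sigma$, find $Q$ with $\mathcal P[Q]=\mu$.

When $d=1$ and $\mu$ is carried by $\theta=-1$, the second problem asks for a boundary $b$ such that the first time $B_t\le b(t)$ has a given law. This is the question attributed to Shiryaev [see Zucca and Sacerdote (2009)], and used to calibrate default models by Hull and White (2001) and Avellaneda and Zhu (2001). Anulova (1980) constructed symmetric two-sided boundaries. Cheng et al. (2006) and Chen et al. (2011) proved existence and uniqueness of one-sided boundaries for scalar diffusions. Later treatments include Ekström and Janson (2016), Beiglböck et al. (2018), and Klump and Savov (2023), who allow general real-valued processes. Chen, Chadam and Saunders (2022) proved higher regularity in one dimension, assuming that the density is continuous and positive on all of $[0,\infty)$ and imposing a further condition at time zero.

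In several dimensions the exit time alone cannot determine a shape, and the additional datum $\Theta$ is suggested by the Minkowski problem. Jerison (1991, 1996) recovered a convex body from the image of its harmonic measure, or of its capacitary measure, under the Gauss map; see also Akman and Mukherjee (2024). Problem 2 is the corresponding question for caloric measure. Formally, if $\mu=f\,dt\,d\theta$, the density $u$ of the surviving paths solves
$$\partial_tu=\tfrac12\Delta u\ \text{ in }Q,\qquad u=0\ \text{ on }\partial Q_t,\qquad u(0,\cdot)=\delta_0,$$
with the free boundary condition
$$\tfrac12|\nabla u|\,\det(\nabla^2_\Sigma h_Q+h_Q\,\mathrm{Id})=f(t,\theta).\tag{1.1}$$
Here $\nabla u$ is evaluated at the boundary point with normal $\theta$.

Following Chen et al. (2011), let $P_0$ be the class of continuous, positive, nonincreasing functions $p$ on $[0,\infty)$ with $p(0)=1$. Set
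$$\mathcal Q_0=\{\text{convex tubes }Q\mid \mathbb P(\tau_Q>\cdot)\in P_0\},$$
$$\mathcal M_0=\{\text{Borel measures }\mu\text{ on }(0,\infty)\times\Sigma\mid 1-\mu((0,\cdot\,]\times\Sigma)\in P_0\}.$$
If $\mu_0,\mu_1$ have densities $f_0,f_1$ with respect to a common measure, $\mu_0^{1-\lambda}\mu_1^\lambda$ denotes the measure with density $f_0^{1-\lambda}f_1^\lambda$. It is at most $(1-\lambda)\mu_0+\lambda\mu_1$, so this operation preserves $\mathcal M_0$. Let $\Phi$ be the standard normal distribution function.

**Theorem 1.**

1. *Let $Q\in\mathcal Q_0$ and $\tau=\tau_Q$. Almost surely on $\{\tau<\infty\}$, the point $B_\tau$ lies on $\partial Q_\tau$, and $Q_\tau$ has exactly one outer unit normal there.*

2. *The map $\mathcal P:\mathcal Q_0\to\mathcal M_0$ is a bijection. Its inverse $\mathcal B$ is monotone: if $\mu\le\mu'$ on $(0,t]\times\Sigma$, then $\mathcal B[\mu']_t\subset\mathcal B[\mu]_t$.*

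3. *For $\mu_0,\mu_1\in\mathcal M_0$, $0<\lambda<1$ and $t>0$,*
$$(1-\lambda)\,\mathcal B[\mu_0]_t+\lambda\,\mathcal B[\mu_1]_t\ \subset\ \mathcal B[\mu_0^{1-\lambda}\mu_1^\lambda]_t.\tag{1.2}$$

4. *Let $\mu,\mu'\in\mathcal M_0$, and let $h,h'$ be the support functions of $\mathcal B[\mu],\mathcal B[\mu']$. Suppose that $m=\mu((0,t]\times\Sigma)>0$ and that $e^{-\varepsilon}\mu\le\mu'\le e^\varepsilon\mu$ on $(0,t]\times\Sigma$, where $0<\varepsilon<\frac12\log(1/m)$. Then for each $\theta$, either $h(t,\theta)=h'(t,\theta)=\infty$, or both are finite and*
$$|h'(t,\theta)-h(t,\theta)|\le\frac{2\varepsilon}{\log(1/m)}\Big(h(t,\theta)+\sqrt t\,\Phi^{-1}(\sqrt m)\Big).\tag{1.3}$$

5. *Let $\mu\in\mathcal M_0$, $h=h_{\mathcal B[\mu]}$, and let $I\subset(0,\infty)$ be an open interval. Then $\mu$ has a positive $C^\infty$ density on $I\times\Sigma$ if and only if $h$ is finite and $C^\infty$ there with $\nabla_\Sigma^2h+h\,\mathrm{Id}$ positive definite. In that case (1.1) holds classically.* (For $d=1$ the condition on the matrix is void and its determinant is $1$.)

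For example, there is exactly one convex tube with a given exponential exit time and an independent exit normal of given law. It is smooth whenever that law has a smooth positive density. For $d=1$ the theorem covers two boundaries with separately prescribed crossing laws. In Shiryaev's one-sided problem, (1.2) says that $b(t)$ is a convex function of $\log f$. We treat only Brownian motion, so the scalar results above for other processes are not contained in ours.

The proof starts from polyhedral barriers monitored at discrete times. For these, the probability of leaving at a given time through a given face is log-concave in the barrier. A comparison principle turns this into (1.2), and (1.3) follows. Applying (1.3) to a local time change of the solution shows that the tube moves at bounded speed. Its caloric measure is then comparable with the harmonic measure of its slices. This makes Caffarelli's Monge–Ampère theory available, and a hodograph transformation completes the argument.

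Section 2 treats exit normals and comparison, and Section 3 existence. Section 4 proves concavity and stability. Sections 5 and 6 are devoted to regularity.

## 2. Crossing times of lower-semi-continuous barriers

It is convenient to describe tubes by functions that need not be support functions.

**Definition 1.** A *barrier* is a lower-semi-continuous function $h:(0,\infty)\times\Sigma\to[-\infty,\infty]$. It defines the convex tube
$$Q[h]=\{(t,x)\mid\theta\cdot x<h(t,\theta)\ \ \forall\theta\in\Sigma\},$$
with exit time $\tau_h$. We call $h$ *admissible* if $\tau_h>0$ a.s. and, a.s. on $\{\tau_h<\infty\}$, the function $\theta\mapsto\theta\cdot B_{\tau_h}-h(\tau_h,\theta)$ has a finite maximum attained at a single point $\Theta_h$. The law of $(\tau_h,\Theta_h)$ on $\{\tau_h<\infty\}$ is then denoted by $\mu_h$.

For every convex tube $Q$, the function $h_Q$ is a barrier and $Q[h_Q]=Q$. The time $\tau_h$ is the infimum of the times occurring in the relatively closed random set
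$$Z=\{(t,\theta)\mid\theta\cdot B_t\ge h(t,\theta)\}.$$
Let $Z^\circ$ be the subset on which the inequality is strict.

**Lemma 2.1.** *Suppose that $\tau_Q>0$ a.s. and $Q_s\neq\emptyset$ for all $s\le t$. Then the support of $\mathbb P(\tau_Q>t,\,B_t\in\cdot)$ is $\overline{Q_t}$.*

*Proof.* Choose $\varepsilon<t$ with $\mathbb P(\tau_Q>\varepsilon)>0$, and choose $x_0\in Q_\varepsilon$ in the support of $\mathbb P(\tau_Q>\varepsilon,B_\varepsilon\in\cdot)$. Let $x\in Q_t$. Since $Q$ is open with convex slices, a partition of unity gives a continuous curve $\gamma_s\in Q_s$, $\varepsilon\le s\le t$, from $x_0$ to $x$. A uniform neighborhood of this curve lies in $Q$. Brownian motion follows the curve to any given accuracy with positive probability. ∎

**Lemma 2.2.** *Let $h$ be a barrier and $\tau=\tau_h$.*

1. *Almost surely, $Z^\circ$ is dense in $Z$.*
2. *Suppose that $Q[h]\in\mathcal Q_0$. Almost surely on $\{\tau<\infty\}$, there is exactly one $\theta$ with $(\tau,\theta)\in Z$, and it satisfies $\theta\cdot B_\tau=h(\tau,\theta)$.*

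*Proof.* Fix a countable family $\mathcal A$ of closed spherical caps, containing $\Sigma$, whose interiors form a base.

1. For $A\in\mathcal A$ and rationals $0<a<c$, put
$$M(x)=\max_{[a,c]\times A}\{\theta\cdot(x+B_t-B_a)-h(t,\theta)\}.$$
If $M(x)=0$ and $\theta$ is a maximizing direction, then $M(x+r\theta)\ge r$ for $r>0$. So $\{M=0\}$ lies in the boundary of the convex set $\{M\le0\}$ and is Lebesgue null. As $B_a$ has a density and is independent of $M$, we have $M(B_a)\ne0$ a.s. Thus every set $[a,c]\times A$ that meets $Z$ also meets $Z^\circ$.

2. For any function $F:(0,\infty)\to[-\infty,\infty]$, only countably many $t$ satisfy $\limsup_{s\uparrow t}F(s)<F(t)$. Indeed, those $t$ for which a given rational separates the two sides are right endpoints of disjoint intervals. Apply this to
$$m_A(t,x)=\max_{\theta\in A}\{\theta\cdot x-h(t,\theta)\},\qquad A\in\mathcal A,\ x\in\mathbb Q^d.$$
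Since $m_A(t,x)\le m_A(t,y)+|x-y|$, we obtain a deterministic countable set $N$ such that, for every continuous path $\gamma$,
$$m_A(t,\gamma_t)\le\limsup_{s\uparrow t}m_A(s,\gamma_s)\qquad\forall t\notin N,\ A\in\mathcal A.\tag{2.1}$$
Almost surely $\tau\notin N\cup\{0\}$. Taking $A=\Sigma$ gives $m_\Sigma(\tau,B_\tau)=0$ on $\{\tau<\infty\}$.

It remains to exclude two distinct directions. Any two lie in caps $A,A'\in\mathcal A$ for which some $v\in\mathbb Q^d$ satisfies $v\cdot\theta\ge1$ on $A$ and $v\cdot\theta\le-1$ on $A'$. Fix such $A,A',v$ and a rational $a>0$. Condition on the increments after time $a$, and define
$$\sigma_A(x)=\inf\{t\ge a\mid m_A(t,x+B_t-B_a)\ge0\},$$
$$E=\{x\mid\sigma_A(x)=\sigma_{A'}(x)\in(a,\infty)\setminus N\}.$$
Suppose that $x$ and $x+rv$ both belong to $E$, with $r>0$. Then
$$\sigma_A(x+rv)\le\sigma_A(x)=\sigma_{A'}(x)\le\sigma_{A'}(x+rv)=\sigma_A(x+rv),$$
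so all these times equal some $t\notin N$. Hence $m_A(s,x+B_s-B_a)$ is at most $-r$ for $a\le s<t$ and is nonnegative at $s=t$. This contradicts (2.1).

The Borel set $E$ therefore meets each line parallel to $v$ at most once, so $B_a\notin E$ a.s. A tie at time $\tau$ would put $B_a$ in $E$ for one of the countably many choices of $A,A',v,a$. ∎

Taking $h=h_Q$ proves the first assertion of Theorem 1. More generally, if $Q=Q[h]\in\mathcal Q_0$, then $h$ is admissible. Since $h_Q\le h$, we have $\Theta_h=\Theta$, and so $\mu_h=\mathcal P[Q]$.

The next argument is a variant of the one used by Loynes (1970) for Root's barriers.

**Proposition 1** (Comparison). *Let $h,h'$ be admissible, with $\mu_h\le\mu_{h'}$ on $(0,t]\times\Sigma$, and suppose that the slices of $Q[h']$ are nonempty. Then $Q[h']_t\subset Q[h]_t$.*

*Proof.* Write $(\tau,\Theta)$ and $(\tau',\Theta')$ for the exit data, and let $E=\{(s,\theta)\mid s\le t,\ h(s,\theta)<h'(s,\theta)\}$.

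If $\tau\le t$ and $\tau<\tau'$, then $h(\tau,\Theta)\le\Theta\cdot B_\tau<h'(\tau,\Theta)$, so $(\tau,\Theta)\in E$.

If $(\tau',\Theta')\in E$, then $\tau\le\tau'\le t$. Either we are in the previous case, or $\tau=\tau'$ and
$$\Theta\cdot B_\tau-h(\tau,\Theta)\ge\Theta'\cdot B_\tau-h(\tau,\Theta')>\Theta'\cdot B_\tau-h'(\tau,\Theta')\ge\Theta\cdot B_\tau-h'(\tau,\Theta).$$
Again $(\tau,\Theta)\in E$.

The events $\{\tau\le t<\tau'\}$ and $\{(\tau',\Theta')\in E\}$ are disjoint. Hence
$$\mathbb P(\tau\le t<\tau')\le\mu_h(E)-\mu_{h'}(E)\le0 .$$
By Lemma 2.1, $Q[h']_t\subset\overline{Q[h]_t}$. Now take interiors. ∎

## 3. Approximating sequences for the inverse problem

For each $n$, partition $\Sigma$ into finitely many nonempty Borel sets $\Sigma_j$ of diameter at most $2^{-n}$. Choose $\theta_j\in\Sigma_j$ and put $t_k=k2^{-n}$. A *simple barrier* takes values in $(-\infty,\infty]$ at the points $(t_k,\theta_j)$ and equals $+\infty$ elsewhere. Simple barriers are admissible because $B_{t_k}$ has a density. Given $\mu$, let $\mu^n$ put mass $\mu((t_{k-1},t_k]\times\Sigma_j)$ at $(t_k,\theta_j)$.

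As in Anulova (1980) and Klump and Savov (2023), we pass to the limit by $\Gamma$-convergence. Every sequence of barriers has a subsequence $h_n$ and a barrier $h$ with the following two properties [Dal Maso (1993), Theorem 8.5]:

- **(Γ1)** $\liminf h_n(z_n)\ge h(z)$ whenever $z_n\to z$;
- **(Γ2)** for each $z$ there are $z_n\to z$ with $h_n(z_n)\to h(z)$.

By (Γ1), each compact subset of $Q[h]$ lies in $Q[h_n]$ for large $n$.

**Proposition 2.** *For $\mu\in\mathcal M_0$ there are simple barriers $h_n$ with $\mu_{h_n}=\mu^n$. Every subsequential $\Gamma$-limit $h$ satisfies $Q[h]\in\mathcal Q_0$ and $\mathcal P[Q[h]]=\mu$.*

*Proof.* Let $p(t)=1-\mu((0,t]\times\Sigma)$.

*Construction.* Suppose that $h_n$ has been chosen up to time $t_{k-1}$. The measure $\rho=\mathbb P(\tau_{h_n}>t_{k-1},B_{t_k}\in\cdot)$ is then known. It is absolutely continuous and has mass $p(t_{k-1})$. Put $m_j=\mu^n\{(t_k,\theta_j)\}$, and set $h_n(t_k,\theta_j)=\infty$ when $m_j=0$.

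For the remaining indices we use the variational method of semi-discrete transport [Aurenhammer, Hoffmann and Aronov (1998)]. Consider
$$F(c)=\int\max\{0,\max_j(\theta_j\cdot x-c_j)\}\,\rho(dx)+\sum_jm_jc_j .$$
This function is differentiable, since $\rho$ does not charge hyperplanes. It is coercive, since
$$F(c)\ge p(t_k)\max_jc_j^-+\sum_jm_jc_j^+-\mathbb E|B_{t_k}|.$$
At a minimizer, $\partial_jF=0$ says that the set where $\theta_j\cdot x-c_j$ is positive and maximal has $\rho$-measure $m_j$. So we may take $h_n(t_k,\theta_j)=c_j$.

*Convergence.* Write $\tau_n=\tau_{h_n}$ and $\tau=\tau_h$. Part 1 of Lemma 2.2 and (Γ2) give $\limsup\tau_n\le\tau$ a.s. By (Γ1), $\mathbb P(\delta\le\tau_n\le t<\tau)\to0$ for $0<\delta<t$. Also $\mathbb P(\tau_n<\delta)\le1-p(\delta)$, which tends to zero with $\delta$. Hence $\tau_n\to\tau$ in probability in $[0,\infty]$. It follows that $\mathbb P(\tau>t)=p(t)$, so $Q[h]\in\mathcal Q_0$.

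Pass to a subsequence converging almost surely. On $\{\tau<\infty\}$, every limit point $\theta$ of $\Theta_{h_n}$ has $(\tau,\theta)\in Z$, by (Γ1). Part 2 of Lemma 2.2 gives $\Theta_{h_n}\to\Theta_h$. Thus $\mu_h$ is the vague limit of $\mu^n$, which is $\mu$. ∎

Propositions 1 and 2 prove the second assertion of Theorem 1.

**Remark 3.1.** If $\mu$ is carried by $(0,\infty)\times A$ with $A$ closed, the construction gives $h=\infty$ off $A$. For $d=1$ and $A=\{-1\}$ we recover the one-sided problem. For finite $A=\{\theta_1,\dots,\theta_N\}$ we obtain default boundaries for the correlated indices $-\theta_j\cdot B$ that reproduce a given joint law of the time and identity of the first default.

## 4. Concavity and stability of the solution operator

We use the theorem of Prékopa (1971) that a Gaussian measure $\gamma$ satisfies
$$\gamma((1-\lambda)A_0+\lambda A_1)\ge\gamma(A_0)^{1-\lambda}\gamma(A_1)^\lambda$$
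for convex sets $A_0,A_1$. For the direct problem, log-concavity of first-passage likelihoods was exploited by Paninski, Pillow and Simoncelli (2004). Here the comparison principle transfers it to the inverse problem.

**Proposition 3.** *The inclusion (1.2) and the estimate (1.3) hold.*

*Proof.* Put $\mu_\lambda=\mu_0^{1-\lambda}\mu_1^\lambda$. Let $h_n^0,h_n^1,h_n^\lambda$ be the simple barriers of Proposition 2 for $\mu_0,\mu_1,\mu_\lambda$, and let $\bar h_n=(1-\lambda)h_n^0+\lambda h_n^1$.

Consider a simple barrier with values $c_{l,i}$ at $(t_l,\theta_i)$. Up to a null set, exit at $(t_k,\theta_j)$ means that $(B_{t_1},\dots,B_{t_k})$ belongs to the convex set $A(c)$ defined by
$$\theta_i\cdot x_l\le c_{l,i}\quad(l<k,\text{ all }i),\qquad\theta_j\cdot x_k-c_{k,j}\ge\max\{0,\max_i(\theta_i\cdot x_k-c_{k,i})\}.$$
These conditions are jointly convex in $(x,c)$. Therefore
$$(1-\lambda)A(c^0)+\lambda A(c^1)\subset A((1-\lambda)c^0+\lambda c^1),$$
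and this remains true when some entries are $+\infty$. Prékopa's inequality, followed by Hölder's inequality on each cell, gives
$$\mu_{\bar h_n}\ge(\mu_0^n)^{1-\lambda}(\mu_1^n)^\lambda\ge\mu_\lambda^n .$$
The slices of $Q[\bar h_n]$ contain the Minkowski combinations of those of $Q[h_n^0]$ and $Q[h_n^1]$, so they are nonempty. By Proposition 1,
$$(1-\lambda)Q[h^0_n]_s+\lambda Q[h^1_n]_s\subset Q[\bar h_n]_s\subset Q[h_n^\lambda]_s\qquad\forall s>0.\tag{4.1}$$

Take a subsequence along which $h_n^0,h_n^1,h_n^\lambda$ all $\Gamma$-converge. Let $x_i\in\mathcal B[\mu_i]_t$ and $x=(1-\lambda)x_0+\lambda x_1$. For some $r>0$ and all large $n$, the cylinder $\{|s-t|\le r,\ |y-x_i|\le r\}$ lies in $Q[h_n^i]$ for $i=0,1$. By (4.1), $h_n^\lambda(s,\theta)\ge\theta\cdot x+r$ for $|s-t|\le r$. Now (Γ2) gives $x\in\mathcal B[\mu_\lambda]_t$, which proves (1.2).

For (1.3), let $\delta=\frac12\log(1/m)$. For $s\le\delta$, the restriction of $e^s\mu$ to $(0,t]\times\Sigma$ belongs to $\mathcal M_0$. Let $H(s)$ be the support function of the corresponding tube at $(t,\theta)$. By (1.2), $H$ is concave. By monotonicity,
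$$H(0)=h(t,\theta),\qquad H(\varepsilon)\le h'(t,\theta)\le H(-\varepsilon).$$
For $s=\delta$ the probability of surviving to time $t$ is $1-\sqrt m$, and survival implies $\theta\cdot B_t<H(\delta)$. Hence $H(\delta)\ge-\sqrt t\,\Phi^{-1}(\sqrt m)$.

If $H(0)=\infty$, concavity gives $H(\varepsilon)=\infty$. Otherwise it bounds both $H(-\varepsilon)-H(0)$ and $H(0)-H(\varepsilon)$ by $(\varepsilon/\delta)(H(0)-H(\delta))$. ∎

## 5. Weak regularity of the free boundary

In this section and the next, $\mu\in\mathcal M_0$ has a positive $C^\infty$ density $f$ on $I\times\Sigma$. We write $Q=\mathcal B[\mu]$, $h=h_Q$ and $\tau=\tau_Q$. Open balls in $\mathbb R^d$ are denoted by $U(x,r)$, and those in $\mathbb R^{d-1}$ by $U'(x',r)$. The symbol $\asymp$ means comparability up to positive constants.

### 5.1. Regularity in time

**Lemma 5.1.** *The function $R(t)=\sup\{|x|\mid x\in Q_t\}$ is locally bounded on $I$.*

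*Proof.* If $R(s)=\infty$, then $Q_s$ contains a ray, and $h(s,\cdot)=\infty$ on an open hemisphere. Since $h(\tau,\Theta)=\Theta\cdot B_\tau$ is finite and $f>0$, the function $R$ is finite a.e. on $I$.

Fix $[t_0,t_1]\subset I$ with $R(t_0)<\infty$, and let $t\in(t_0,t_1]$. For a large constant $L\ge R(t_0)$ put
$$\eta_k=2^{-k}(t-t_0),\qquad r_k=2^{-k/3}L,\qquad R_k=L+2\sum_{j<k}r_j\le11L .$$
We claim that for every $k\ge0$ there is $s_k\in[t-\eta_k,t)$ with $R(s_k)\le R_k$. Take $s_0=t_0$.

Suppose that $s_k$ exists but $s_{k+1}$ does not. For every $s\in J=[t-\eta_{k+1},t)$ we then have $R(s)>R_k+2r_k$. So $h(s,\cdot)\ge R_k+r_k$ on a cap $\{\theta\cdot e\ge1-r_k/(11L)\}$, whose measure is at least $c2^{-kd}$. An exit through such a cap requires $B$ to move a distance $r_k$ during $[s_k,t]$. With $N=3d+3$, the maximal inequality gives
$$c\,2^{-kd}\eta_k\le\mathbb P\Big(\sup_{s\le\eta_k}|B_s|\ge r_k\Big)\le C(\eta_k/r_k^2)^N .$$
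The powers of $2^k$ cancel, leaving $L^{2N}\le C(t_1-t_0)^{N-1}$. This is false for large $L$, independently of $k$ and $t$. The claim follows, and lower semi-continuity of $R$ gives $R(t)\le11L$. ∎

We shall use the following form of Appell's transformation. Let $\varphi$ be smooth on $[0,T]$, with $\varphi(0)=0$, $\varphi'(0)=1$ and $\varphi'>0$. Put $a=(\varphi')^{-1/2}$ and $k=a'/a$. If $W$ is Brownian motion started at $x$, then
$$Y_t=a(t)W_{\varphi(t)}$$
is a diffusion started at $x$, with unit diffusion matrix and drift $k(t)Y_t$. By Girsanov's theorem and Itô's formula, its law up to a stopping time $\sigma\le T$ has density
$$\exp\Big(\tfrac12\big[k(t)|W_t|^2\big]_0^\sigma-\tfrac12\int_0^\sigma\big((k'+k^2)|W_t|^2+kd\big)\,dt\Big)\tag{5.1}$$
with respect to the law of $W$. The exponent is bounded on paths that stay in a fixed ball at the times in $[0,\sigma]\cap\operatorname{supp}k$.

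**Proposition 4.** *The function $h$ is locally Lipschitz in $t\in I$, uniformly in $\theta$.*

*Proof.* Let $J\subset I$ be a compact interval, and let $\chi\in C_c^\infty(I)$ equal $1$ near $J$. For small $\varepsilon>0$, take $\varphi(t)=t+\varepsilon\chi(t)$ and $Q^\varepsilon_t=a(t)Q_{\varphi(t)}$.

The process $Y_t=a(t)B_{\varphi(t)}$ leaves $Q^\varepsilon$ at time $\varphi^{-1}(\tau)$ with normal $\Theta$. The law of this pair agrees with $\mu$ off the support of $\chi$, and has density $f(\varphi(t),\theta)\varphi'(t)$ on $I\times\Sigma$. By Lemma 5.1, the exponent in (5.1) is $O(\varepsilon)$ up to the exit time from $Q^\varepsilon$. Consequently $Q^\varepsilon\in\mathcal Q_0$ and
$$e^{-C\varepsilon}\mu\le\mathcal P[Q^\varepsilon]\le e^{C\varepsilon}\mu .$$
For $t\in J$ we have $Q_t^\varepsilon=Q_{t+\varepsilon}$, and $\mu((0,t]\times\Sigma)$ stays in a compact subset of $(0,1)$. So (1.3) gives $|h(t+\varepsilon,\theta)-h(t,\theta)|\le C\varepsilon$. ∎

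Fix $t_0\in I$ and move the spatial origin to a point of $Q_{t_0}$. There are positive constants $r_0,R_0,s_0,L$ such that, for $|t-t_0|\le s_0$ and $|s|\le s_0$,
$$U(0,4r_0)\subset Q_{t+s}\subset U(0,R_0),\qquad e^{-L|s|}Q_t\subset Q_{t+s}\subset e^{L|s|}Q_t .\tag{5.2}$$
All constants below are uniform in such $t$. Write $K=Q_t$ and $U_0=\overline{U(0,r_0)}$. Let $g(x)$ be the probability that Brownian motion from $x$ hits $U_0$ before leaving $K$. Then
$$g\big(\tfrac12(x+y)\big)\ge c\,g(x)\qquad\forall x,y\in K.\tag{5.3}$$
Indeed, by scaling, a path from $\frac12(x+y)$ hits $\frac12(U_0+y)$ before leaving $\frac12(K+y)\subset K$ with probability $g(x)$. That ball is at distance at least $r_0$ from $\partial K$, so $g\ge c$ on it.

The density $u(t,\cdot)$ of $\mathbb P(\tau>t,B_t\in\cdot)$ is the Dirichlet Green function of $Q$. It is caloric in $Q$ and bounded by the Gaussian kernel. It is positive in $Q$ by Lemma 2.1 and the strong maximum principle. By time reversal,
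$$u(t,x)=\mathbb E_x\big[u(t-s_0,W_{s_0});\ W_s\in Q_{t-s}\ \ \forall s\le s_0\big].\tag{5.4}$$

**Lemma 5.2.** *We have $u(t,\cdot)\asymp g$ on $K$.*

*Proof.* Choose $M\ge L$ with $e^{(L-M)s_0}R_0\le r_0$.

By (5.2) and (5.4),
$$u(t,x)\le C\,\mathbb P_x(W_s\in e^{Ls}K\ \ \forall s\le s_0).$$
Let $\varphi$ solve $\varphi'=e^{2M\varphi}$ up to the time $T$ at which $\varphi(T)=s_0$, so that $a=e^{-M\varphi}$. On the displayed event, $Y$ stays in $K$ during $[0,T]$ and ends in $U_0$. By (5.1), the probability of this is at most $C$ times the same probability for $W$, which is at most $g(x)$.

For the lower bound take $a(s)=e^{-Ms}$ and $T=s_0$. If $W$ stays in $K$ until time $\varphi(s_0)$, then $Y_s\in e^{-Ls}K$ for $s\le s_0$, and $Y_{s_0}\in U_0$. Since $u(t-s_0,\cdot)\ge c$ on $U_0$, formulas (5.1) and (5.4) give
$$u(t,x)\ge c\,\mathbb P_x(W\text{ stays in }K\text{ until }\varphi(s_0)).$$
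The right side is at least $c\,g(x)$, by the strong Markov property at the hitting time of $U_0$. ∎

### 5.2. Regularity in space

Assume for the next two lemmas that $d\ge2$. Let $\omega$ be the harmonic measure of $K$ with pole $0$. By (5.2), $K$ is a Lipschitz domain with uniform constants, and outside $U_0$ the function $g$ is comparable with its Green function. We recall the estimates of Dahlberg (1977) and Jerison and Kenig (1982, Section 4). For $y\in\partial K$ and $r<r_0$,
$$\omega(U(y,2r))\asymp\omega(U(y,r))\asymp r^{d-2}\sup_{U(y,r)}g\asymp r^{d-2}g(z),\tag{5.5}$$
where $z$ is any point of $K$ with $|z-y|\asymp\operatorname{dist}(z,\partial K)\asymp r$.

**Lemma 5.3.** *For a Borel set $E\subset\partial K$, let $N(E)\subset\Sigma$ be the set of outer normals at points of $E$. Then $|N(E)|\asymp\omega(E)$.*

*Proof.* For small $\rho$ put
$$\pi_\rho=\rho^{-2}\,\mathbb P\big(t<\tau\le t+\rho^2,\ (B_\tau,\Theta)\in\cdot\,\big).$$
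During this time interval the boundary stays within $C\rho^2$ of $\partial K$. We claim that
$$\pi_\rho(U(y,\rho)\times\Sigma)\asymp\omega(U(y,\rho))\qquad\forall y\in\partial K.\tag{5.6}$$

Let $g^*=\sup_{U(y,\rho)}g$. Choose a ball of radius $c\rho$ in $K\cap U(y,\rho/4)$, at distance at least $c\rho$ from $\partial K$. By Lemma 5.2 and (5.5), the surviving paths that lie in this ball at time $t$ have mass at least $c\rho^dg^*$. With probability bounded below, such a path stays in $U(y,\rho)$ for time $\rho^2$ and ends at distance at least $\rho/4$ from $K$. It has then left $Q$. This gives the lower bound in (5.6).

By (5.5), $\sup_{U(y,2^j\rho)}g\le C^jg^*$ for all $j\ge0$. The Markov property at time $t$ and the Gaussian tail bound therefore give
$$\rho^2\,\pi_\rho(U(y,\rho)\times\Sigma)\le C\sum_{j\ge0}(2^j\rho)^dC^jg^*e^{-c4^j}\le C\rho^dg^*,$$
which is the upper bound.

Let $\pi$ be a weak limit point of $\pi_\rho$ as $\rho\to0$. Summing (5.6) over a maximal $\rho/2$-separated subset of $\partial K$, against a nonnegative continuous test function, shows that the first marginal of $\pi$ is comparable with $\omega$. The second marginal is $f(t,\theta)\,d\theta$. By continuity of $h$, the measure $\pi$ is carried by pairs $(x,\theta)$ with $\theta$ normal to $K$ at $x$. Almost every $\theta$ is normal at only one point. Hence $\pi(E\times\Sigma)=\int_{N(E)}f(t,\theta)\,d\theta\asymp|N(E)|$. ∎

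Given a boundary point, rotate it onto the negative $x_d$-axis. Over $U'(0,3r_0)$ the lower boundary of $K$ is the graph of a convex function $\psi$ with uniformly bounded Lipschitz constant. By Lemma 5.3, its Monge–Ampère measure $\nu(E)=|\partial\psi(E)|$ is comparable with the projection of $\omega$.

Let $O=U'(0,r_1)$ with $r_1$ small and fixed. A *section* is a nonempty set $S=\{x'\in O\mid\psi<\ell\}\Subset O$, with $\ell$ affine. Write $S^\lambda$ for its dilation by $\lambda$ about its centroid. The idea of proving that harmonic measure is doubling on sections, in order to apply Caffarelli's theory, is due to Jerison (1991). We give a short proof of this property from (5.3).

**Lemma 5.4.** *Every section satisfies $\nu(S)\le C\nu(S^{1/2})$.*

*Proof.* Let $x_0'$ be the centroid, $r=\operatorname{dist}(x_0',\partial S)$, and $\widehat S=S+U'(0,r)\subset S^2$. Since $S-x_0'\subset-(d-1)(S-x_0')$, the section lies in a slab of width $dr$.

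The slope of $\ell$ is a subgradient of $\psi$, so it is bounded, and $\ell=\psi$ on $\partial S$. Thus $|\ell-\psi|\le C_1r$ on $\widehat S$. The affine map
$$z(x')=(x',\ \ell(x')+(C_1+1)r)$$
therefore sends $\widehat S$ to points of $K$ whose height above the graph is comparable with $r$. By (5.5),
$$\nu(U'(x',r))\asymp\nu(U'(x',r/4))\asymp r^{d-2}g(z(x'))\qquad\forall x'\in\widehat S .$$
Three applications of (5.3) with $y=z(x_0')$ give $g(z(x'))\le Cg(z(x_0'+\frac18(x'-x_0')))$. Using Fubini's theorem and $S^{1/4}+U'(0,r/4)\subset S^{1/2}$, we conclude that
$$\nu(S)\le\frac Cr\int_{\widehat S}g(z(x'))\,dx'\le\frac Cr\int_{S^{1/4}}g(z(x'))\,dx'\le C\nu(S^{1/2}).\qquad∎$$

We need the following results of Caffarelli (1990a, 1990b, 1991); see also Jerison (1996). Let $\psi$ be convex and Lipschitz on $O$, with $\nu(S)\le C\nu(S^{1/2})$ for all sections.

- **(C1)** If the set where $\psi$ agrees with a supporting affine function contains more than one point, it has no extreme point in $O$.
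- **(C2)** If $\psi$ is strictly convex, then $\psi\in C^{1,\alpha}_{\rm loc}$ for some $\alpha=\alpha(d,C)\in(0,1)$.
- **(C3)** If in addition $\nu$ has a positive $C^\alpha$ density, then $\psi\in C^{2,\alpha}_{\rm loc}$.

The interior bounds depend only on the data just mentioned and on the modulus of strict convexity.

We now allow $d=1$ again. Let $\mathbf n(\xi)=(\xi,-1)/\sqrt{1+|\xi|^2}$.

**Proposition 5.** *Near each boundary point with $t\in I$, after a rotation, $Q=\{x_d>\psi(t,x')\}$. The function $\psi$ is Lipschitz in $t$ and uniformly $C^{2,\alpha}$ in $x'$, with $D^2\psi$ uniformly positive definite. The gradient $\nabla u$ is Hölder continuous up to the boundary and does not vanish there. Moreover,*
$$\det D^2\psi=\frac{(1+|D\psi|^2)^{(d+1)/2}\,|\nabla u|}{2f(t,\mathbf n(D\psi))}.\tag{5.7}$$

*Proof.* Every face of the compact set $\overline{Q_t}$ has an extreme point. Applying (C1) in a chart centered there shows that $Q_t$ is strictly convex. These bodies form a compact family for $|t-t_0|\le s_0$, so they have a common modulus of strict convexity. By (C2), $\psi(t,\cdot)$ is uniformly $C^{1,\alpha}$. For $d=1$ these statements are vacuous.

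By Proposition 4, $\psi$ is Lipschitz in $t$. The boundary therefore belongs to the parabolic class $C^{1+\alpha,(1+\alpha)/2}$. By Lemma 5.2, $u$ vanishes continuously on it. The gradient of a caloric function vanishing on such a boundary is Hölder continuous up to it [Lieberman (1996), Chapter IV]. Also $g\ge c\operatorname{dist}(\cdot,\partial K)$, by the Hopf lemma for $C^{1,\alpha}$ domains [Widman (1967)]. So Lemma 5.2 gives $|\nabla u|\ge c$ on the boundary.

For $\eta\in C_c^\infty(I\times\mathbb R^d)$, Itô's formula gives the first equality in
$$\mathbb E[\eta(\tau,B_\tau);\tau<\infty]=\iint u\,(\eta_t+\tfrac12\Delta\eta)\,dx\,dt=\frac12\int_I\int_{\partial Q_t}\eta\,|\nabla u|\,dS\,dt.\tag{5.8}$$
The second follows on replacing $u$ by $(u-\varepsilon)^+$, integrating by parts, and letting $\varepsilon\to0$.

Thus the Gauss map of $Q_t$ sends $\frac12|\nabla u|\,dS$ to $f(t,\theta)\,d\theta$ for almost every $t$, and by continuity for every $t$. This map is a homeomorphism. In the chart, $dS=(1+|D\psi|^2)^{1/2}dx'$ and $d\theta=(1+|\xi|^2)^{-d/2}d\xi$. So (5.7) holds in the sense of Aleksandrov. Its right side is positive and Hölder continuous, and (C3) completes the proof. ∎

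## 6. Smoothness of the free boundary

We straighten the boundary by the partial hodograph transformation of Kinderlehrer and Nirenberg (1977), which Chen, Chadam and Saunders (2022) used when $d=1$. Near a boundary point, define $w$ by
$$u(t,y',w(t,y))=y_d,\qquad y_d\ge0 .$$
Then $w(t,y',0)=\psi(t,y')$, the gradient $Dw$ is Hölder continuous, $w_d>0$, and $w$ is smooth for $y_d>0$. Let $D'$ denote differentiation in $y'$. The heat equation and (5.7) become
$$2w_t=\Delta'w-\frac{2D'w\cdot D'w_d}{w_d}+\frac{1+|D'w|^2}{w_d^2}\,w_{dd}\qquad\text{for }y_d>0,\tag{6.1}$$
$$\log\det D'^2w+\log w_d=\Psi(t,D'w)\qquad\text{for }y_d=0,\tag{6.2}$$
where $\Psi(t,\xi)=\log\big[(1+|\xi|^2)^{(d+2)/2}/(2f(t,\mathbf n(\xi)))\big]$ is smooth. We abbreviate (6.1) as $w_t=a(Dw):D^2w$; the matrix $a$ is positive definite.

The boundary condition is of second order and contains no time derivative, so we first prove the appropriate linear estimate. After translating the coordinates, let
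$$V_r=\{|t|<r,\ |y_i|<r\ (i<d),\ 0<y_d<r\},$$
and let $\Pi_r$ be its face $\{y_d=0\}$. Fix $q>d+2$ and $s=1-1/q$. Let $\mathbb Y=W_q^{s,s/2}$ be the parabolic Slobodeckij space on the face. On the whole hyperplane its norm is
$$\|v\|_q+\Big(\int\|v(\cdot+k)-v\|_q^q\,\|k\|^{-sq-d-1}\,dk\Big)^{1/q},$$
where $\|k\|$ is the parabolic length of the translation $k$. Since $sq>d+1$, the space $\mathbb Y$ is an algebra of Hölder continuous functions, locally stable under composition with smooth functions. Define $\mathbb X(r)$ by the norm
$$\|z\|_{\mathbb X(r)}=\|z\|_{W_q^{2,1}(V_r)}+\|D'^2(z|_{\Pi_r})\|_{\mathbb Y}.$$

We use two standard facts [Ladyženskaja, Solonnikov and Ural'ceva (1968), Chapters II and IV]. For $z\in W_q^{2,1}$, the traces of $z$ and $Dz$ lie in $W_q^{1+s,(1+s)/2}$ and $\mathbb Y$, respectively. The Dirichlet problem with right side in $L^q$ and boundary data in the first of these spaces satisfies the $W_q^{2,1}$ estimate.

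**Lemma 6.1.** *Let $a$ be a uniformly continuous, uniformly positive definite matrix on $V_R$, and let $c\in L^q$. Let $b,\beta\in\mathbb Y$, with $b$ uniformly positive definite and $\inf\beta_d>0$. Suppose that $z\in\mathbb X(R)$ satisfies*
$$z_t-a:D^2z-c\cdot Dz=F\ \text{ in }V_R,\qquad b:D'^2z+\beta\cdot Dz=G\ \text{ on }\Pi_R.\tag{6.3}$$
*Then, for $r<R$,*
$$\|z\|_{\mathbb X(r)}\le C\big(\|F\|_{L^q(V_R)}+\|G\|_{\mathbb Y(\Pi_R)}+\|z\|_{L^q(V_R)}\big).$$
*The constant depends only on $d,q,r,R$ and the stated bounds and moduli of the coefficients.*

*Proof.* Write $\zeta$ for the trace of $z$.

*Constant coefficients.* Suppose that $z$ has compact support in the closed half-space, and consider
$$z_t-\Delta z+z=F,\qquad b:D'^2\zeta+\beta_dz_d=G,$$
with $b$ and $\beta_d$ constant. Let $z^0$ solve the first equation with zero boundary values. Take the Fourier transform in $(t,y')$, with dual variables $(\xi_0,\xi)$, and put $\Lambda=(1+i\xi_0+\xi\cdot\xi)^{1/2}$. The transform of $z-z^0$ is $e^{-y_d\Lambda}\widehat\zeta$. Therefore
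$$(b\xi\cdot\xi+\beta_d\Lambda)\,\widehat\zeta=\beta_d\widehat{z^0_d}-\widehat G .$$

Let each dual variable range over a sufficiently thin complex double sector about the real axis. Then $b\xi\cdot\xi$ has small argument and modulus comparable with $|\xi|^2$, while $|\arg\Lambda|\le\pi/3$. The functions
$$\frac{\xi_i\xi_j}{b\xi\cdot\xi+\beta_d\Lambda},\qquad\frac{\Lambda}{b\xi\cdot\xi+\beta_d\Lambda}$$
are thus bounded and holomorphic on this product of sectors. By Cauchy's estimates they satisfy the hypotheses of the Marcinkiewicz multiplier theorem, so they act boundedly on $L^q$. As they commute with translations, they also act boundedly on $\mathbb Y$.

This bounds $D'^2\zeta$ and $\Lambda\zeta$ in $\mathbb Y$ by $C(\|F\|_q+\|G\|_{\mathbb Y})$. The norm $\|\Lambda\zeta\|_{\mathbb Y}$ is equivalent to the norm of $\zeta$ in $W_q^{1+s,(1+s)/2}$. The Dirichlet estimate now gives $\|z\|_{\mathbb X}\le C(\|F\|_q+\|G\|_{\mathbb Y})$.

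*Variable coefficients.* Multiply $z$ by a cutoff with small support near a point of the face, and freeze $a,b,\beta$ at that point. A linear change of variables preserving the half-space turns $a$ into the identity and preserves the positivity of $b$ and $\beta_d$. For the boundary errors we use
$$\|ev\|_{\mathbb Y}\le C\sup_{\operatorname{supp}v}|e|\,\|v\|_{\mathbb Y}+C\|e\|_{\mathbb Y}\|v\|_\infty .$$
All errors of top order then carry the oscillation of a coefficient as a factor, and can be absorbed.

The other errors come from the cutoff, from $c\cdot Dz$, from the tangential part of $\beta$, and from the last term of the product estimate. They are controlled by
$$\|z\|_\infty+\|Dz\|_\infty+\|D'^2\zeta\|_\infty+\|\zeta\|_{\mathbb Y}+\|D'\zeta\|_{\mathbb Y}\le\varepsilon\|z\|_{\mathbb X}+C\varepsilon^{-M}\|z\|_q .$$
This holds for some $M$ by interpolation, since $\mathbb X$ controls Hölder norms of $Dz$ and $D'^2\zeta$.

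Away from the face we use the interior $W_q^{2,1}$ estimate. A partition of unity now gives, for $r\le r'<r''\le R$,
$$\|z\|_{\mathbb X(r')}\le\tfrac12\|z\|_{\mathbb X(r'')}+C(r''-r')^{-M'}\big(\|F\|_q+\|G\|_{\mathbb Y}+\|z\|_q\big).$$
The usual iteration over the radii removes the first term on the right. ∎

**Proposition 6.** *The function $\psi$ of Proposition 5 is $C^\infty$ in $(t,x')$.*

*Proof.* All estimates are local. We first show that $w\in\mathbb X$.

By Proposition 5, $\psi_t$ and $D^2\psi$ are bounded. So $w-\psi$ vanishes on the face and solves a linear parabolic equation with continuous coefficients and bounded right side. Hence $w\in W^{2,1}_{q'}$ for every $q'<\infty$, and $Dw\in C^{\gamma,\gamma/2}$ for every $\gamma<1$.

Let $k$ be a small translation in $(t,y')$. By (6.2), at each time the difference $\psi(\cdot+k)-\psi$ solves a linear uniformly elliptic equation in $y'$. Its coefficients are uniformly Hölder continuous, its right side is $O(\|k\|^\gamma)$, and the difference itself is $O(\|k\|)$. The interior elliptic $W^{2,q}$ estimate gives
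$$\|D^2\psi(\cdot+k)-D^2\psi\|_q\le C\|k\|^\gamma .$$
Taking $\gamma>s$ shows that $D^2\psi\in\mathbb Y$, so $w\in\mathbb X$.

Call derivatives in $t$ and $y'$ *tangential*. We prove by induction that all tangential derivatives of $w$ belong to $\mathbb X$. Assume this up to order $n$. Let $v$ be a tangential derivative of order $n$, and let $z$ be a tangential difference quotient of $v$. Then $z\in\mathbb X$, and $\|z\|_q$ is bounded independently of the step because $v\in W_q^{2,1}$.

Suppose that $n=0$. Subtracting (6.1) and (6.2) from their translates gives (6.3) with $F=0$. The coefficient $c$ is a bounded matrix applied to a translate of $D^2w$, so it is bounded in $L^q$. The functions $b$, $\beta_d$, $\beta'$ and $G$ are averages of $(D'^2w)^{-1}$, $1/w_d$ and derivatives of $\Psi$ along the segment joining $w$ to its translate. They are bounded in $\mathbb Y$ and have the required positivity.

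Suppose that $n\ge1$. Differentiating $n$ times shows that $v$ solves (6.3), with the coefficients of the linearization at $w$ and with right sides $F_v,G_v$ of the following form. Let $w^{(i)}$ stand for tangential derivatives of order less than $n$.

- $F_v$ is a sum of terms, each a smooth function of the $Dw^{(i)}$ multiplied by a single factor $D^2w^{(j)}$.
- $G_v$ is a smooth function of $t$, the $Dw^{(i)}$ and the $D'^2w^{(i)}$.

By the induction hypothesis, the difference quotients of each $w^{(i)}$, including $w$ itself, are bounded in $\mathbb X$. The norm of $\mathbb X$ controls gradients in $L^\infty$, and $\mathbb Y$ is an algebra. It follows that $z$ solves (6.3) with right sides bounded in $L^q$ and $\mathbb Y$.

In both cases Lemma 6.1 bounds $z$ in $\mathbb X$ independently of the step, which completes the induction. Thus all derivatives of $\psi=w|_{y_d=0}$ are continuous. ∎

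*Proof of Theorem 1.* Assertion 1 follows from Lemma 2.2, assertion 2 from Propositions 1 and 2, and assertions 3 and 4 from Proposition 3.

For assertion 5, suppose first that $\mu$ has a smooth positive density on $I\times\Sigma$. By Lemma 5.1 and Propositions 5 and 6, the $\partial Q_t$ form a smooth family of compact hypersurfaces with positive Gauss curvature. Their Gauss maps then form a smooth family of diffeomorphisms. Hence $h$ is smooth and $\nabla_\Sigma^2h+h\,\mathrm{Id}$ is positive definite. Equation (5.7) is (1.1).

Conversely, suppose that $h$ has these properties. Then the lateral boundary of $Q$ is smooth over $I$. By Schauder theory and the Hopf lemma, $u$ is smooth up to this boundary, with $\nabla u\neq0$ there. Formula (5.8) applies. Changing variables by the Gauss map shows that $\mu$ has the density given by the left side of (1.1), which is smooth and positive. ∎
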